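\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Gap distribution for random polynomials mod 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudnick and Sarnak conjectured that the gaps between the fractional parts of a typical non-linear polynomial are exponentially distributed. We prove this along a subsequence, for almost every polynomial of any fixed degree $d\ge3$. More precisely, the first $N_j$ values of a polynomial with uniformly random coefficients converge to a Poisson point process, for a sequence with $\log N_{j+1}/\log N_j\to1$. The proof uses no moments beyond the fourth. We show that a deviation from Poisson statistics makes the point configuration rigid, and that rigidity cannot persist over a long range of scales.
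\end{abstract}

\maketitle

\section{Introduction}

Let $P(t)=\alpha_dt^d+\dots+\alpha_1t+\alpha_0$ be a real polynomial. By Weyl's theorem \cite{Weyl}, the sequence $P(n)$ equidistributes mod 1 unless $\alpha_1,\dots,\alpha_d$ are all rational. The points $P(1),\dots,P(N)$ cut the circle $\R/\Z$ into $N$ arcs, of lengths $g_1,\dots,g_N$ say. Their \emph{gap distribution} is the probability measure
\begin{equation}
G_N(A;P)=\frac{\#\{j\le N\mid Ng_j\in A\}}{N}.
\end{equation}
For independent uniform points the limit is the exponential law. Rudnick and Sarnak \cite{RS} predicted the same for polynomials; we follow the formulation in \cite{MY}.

\begin{conjecture}\label{conj}
Let $d\ge2$. For almost every $\alpha_d$ and every interval $A\subset[0,\infty)$, we have $G_N(A;P)\to\int_Ae^{-s}\,ds$ as $N\to\infty$.
\end{conjecture}

Most of the evidence concerns correlation functions. The pair correlation of $\alpha n^d$ is Poissonian for almost every $\alpha$ \cite{RS}. Marklof and Yesha \cite{MY} obtained an averaged pair correlation for $(n-\alpha)^2/2N$ under an explicit Diophantine condition, and Hille \cite{Hille} has recently treated $\alpha n^2$ for every irrational $\alpha$ of irrationality exponent less than three. Lutsko, Rome and Technau \cite{LRT} proved that the $\ell$-point correlation of $\alpha n^d$ is almost surely Poissonian if $d>(2\ell)^{4\ell}$.

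For a fixed degree these results give finitely many correlations, whereas the gap distribution depends on all of them. The difficulty remains when every coefficient is random. For quadratic polynomials the first four moments of the number of points in a short interval are Poissonian \cite{Pell}, but Sinai \cite{Sinai} showed that high moments are not. In fact they diverge in every degree, because all $N$ points fall into one such interval with probability $\gg N^{-(d+1)(d+2)/2}$. Rudnick, Sarnak and Zaharescu \cite{RSZ} did obtain the exponential law for $\alpha n^2$ along a subsequence, but for a null set of very well approximable $\alpha$.

We obtain the exponential law along a subsequence for typical polynomials.

\begin{thm}\label{thm:ae}
Let $d\ge3$. There is a sequence $N_j\to\infty$ such that, for almost every $(\alpha_1,\dots,\alpha_d)\in\R^d$ and every interval $A\subset[0,\infty)$,
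\begin{equation}\label{eq:gap}
\lim_{j\to\infty}G_{N_j}(A;P)=\int_Ae^{-s}\,ds .
\end{equation}
\end{thm}

Thus, for almost every polynomial, the gap distribution can have no limit other than the conjectured one. Theorem \ref{thm:ae} follows from a statement about all local statistics.

\begin{thm}\label{thm:main}
Let $d\ge3$, and let $\alpha_0,\dots,\alpha_d$ be independent and uniform in $[0,1]$. There is an increasing sequence $N_j$ with $\log N_{j+1}/\log N_j\to1$ along which
\begin{equation}\label{eq:process}
\bigl\{\bigl(n/N,\;N(m-P(n))\bigr)\bigm|(n,m)\in\Z^2\bigr\}
\end{equation}
converges in distribution to the Poisson process of intensity one in $\R^2$. Along this sequence \eqref{eq:gap} holds in probability.
\end{thm}

These theorems fall short of Conjecture \ref{conj} in three respects: we pass to a subsequence, all coefficients are random, and $d=2$ is not covered. They appear nevertheless to be the first to give the exponential law for a set of polynomials of fixed degree that has positive measure.

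The numbers $P(n)+k$ are the energy levels of an integrable system with two degrees of freedom, a rotor with polynomial kinetic energy together with a harmonic oscillator. Our results thus support the Berry--Tabor conjecture \cite{BT}, at the level of the spacing distribution, in a family with finitely many parameters.

\section{Outline of the proof: Decoding and entropy}

Fix $d\ge3$. Let $\mathcal P$ be the space of real polynomials of degree at most $d$, let $B(r)$ be its ball of radius $r$ in the maximum norm on coefficients, and let $\mathcal P_\Z$ be the integer polynomials. We write $\E$ for the mean value of a function on $\mathcal P$ that is periodic under some $c\mathcal P_\Z$. At scale $N$, a point $z=(n,m)\in\Q^2$ has \emph{position} $x=n/N$ and \emph{height} $y=N(m-P(n))$. Replacing $P$ by
\[
P\oplus Q:=P(t)+N^{-1}Q(t/N)
\]
preserves $\E$ and changes $y$ to $y-Q(x)$. For $f\in C_c^\infty(\R^2)$ with $0\le f\le1$ put
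\[
\mathcal D_N(f)=e^{\int f}\,\E\prod_{z\in\Z^2}\bigl(1-f(x,y)\bigr)-1 .
\]
The corresponding quantity vanishes for the Poisson process. The following proposition is the core of the paper.

\begin{prop}\label{prop:key}
Let $f_1,\dots,f_k$ be as above and $\delta_0>0$. There is $\kappa_0>0$ such that, for all large $M$, some power of two $N\in[M\exp(-(\log M)^{1-\kappa_0}),M]$ satisfies $\max_i|\mathcal D_N(f_i)|<\delta_0$.
\end{prop}

Suppose that this fails. At each scale in the range, the presence of a point then biases the configuration some distance away. In Section \ref{sec:codes} we turn the bias into finitely many tests that recognise a point from the others. In Section \ref{sec:labels} we average these tests over the translates of $P$ by polynomials with a prime denominator $p$, slightly larger than $\log M$. This recovers almost all of the roughly $p$ points involved. As a result the configurations form a space of bounded dimension and of entropy $(\log M)^{1-\kappa}$ for some $\kappa>0$ (Section \ref{sec:rigid}).

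Small deformations of a configuration are polynomial in the height (Section \ref{sec:fields}). Invariance under a \emph{quadratic} shear then forces the entropy to drop by $\frac12\log T$ when $N$ is replaced by $N/T$ (Section \ref{sec:key}). There is not enough entropy for this to continue through the whole range.

Several ideas are borrowed. The link between shear invariance and the Poisson property goes back to Davidson's problem on line processes, where random lattices (the case $d=1$) are Kallenberg's counterexample \cite{Kall}; see \cite{FM} for related rigidity questions. The average over $p$ rests on the principle of Gallagher's larger sieve \cite{Gall}, which is also used in \cite{Hille}. The entropy and dimension bounds are modelled on those for locally decodable codes \cite{KT,BDWY}, and Appendix \ref{app} uses multiplicative weights as in \cite{TTV}. The use of unipotent invariance to compare entropies along a diagonal flow is in the spirit of \cite{MT}.

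\section{Background}

\subsection{Independence}
For distinct $n_1,\dots,n_4\in\Q$ the map $P\mapsto(P(n_i))_i$ is rational and onto $\R^4$, since $d\ge3$. Hence functions of the individual values $P(n)$, with rational periods, are \emph{four-wise independent}. We use this without comment to bound the first four moments of point counts.

\begin{lem}\label{lem:max}
Let $X_n$ be bounded, four-wise independent random vectors of fixed dimension, with $\sum\E|X_n|^2\le v\le1$ and $\sum|\E X_n|\le v'$. Outside an event of probability $O(v^{6/5})$, at most one $X_n$ has norm greater than $v^{1/5}$, and the sum of the remaining ones is $O(v'+v^{1/20})$.
\end{lem}

\begin{proof}
Two large terms occur with probability at most $(v^{3/5})^2$. The sum of the $X_n1_{|X_n|\le v^{1/5}}$ has mean at most $v'+v^{4/5}$ and fourth central moment $O(v^{7/5})$. Apply Markov's inequality.
\end{proof}

\subsection{Observables and profiles}
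A \emph{weight} is a smooth, compactly supported function $w:(\Q^2/\Lambda)\times\R^2\to[0,1]$, where $\Lambda\subset\Q^2$ is a lattice and $\Q^2/\Lambda$ is discrete. Put
\[
Y_w(P)=\prod_{z\in\Q^2}\bigl(1-w(z,x,y)\bigr).
\]
An \emph{observable} $Y$ is an average of finitely many $Y_w$, or a finite vector of such averages. Its \emph{profile} is
\[
\phi_n(m)=\E[Y\mid P(n)=m]-\E Y\qquad(n\in\Q,\ m\in\R),
\]
where the first mean is taken over an affine hyperplane.

\begin{lem}\label{lem:profile}
The following hold uniformly in $N$, with constants depending on $Y$.
\begin{enumerate}[(a)]
\item $\phi_n(P(n))$ is the part of the Fourier series of $Y$ with non-zero frequencies proportional to $(1,n,\dots,n^d)$. Hence $\sum_n\E|\phi_n(P(n))|^2\ll1$.
\item $\phi_n''\ll N^2$. If translation by $(j,l)\in\Q^2$ permutes the weights in each component of $Y$, then
\[
\phi_{n+j}\bigl(m+l+N^{-1}Q(n/N)\bigr)=\phi_n(m)+O(|j|/N+\|Q\|).
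\]
\item Let $\Lambda=\Z^2$. If $|\phi_n(m)|\ge\beta$, then $n/N$ and the denominator of $n$ are $O_\beta(1)$. For each $n$, such $m$ lie in $O_\beta(1)$ intervals of length $1/N$ mod $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is orthogonality. For (b), differentiate the weights and note that, given $P(n)$, the number of points in their support has bounded second moment. For (c), part (b) shows that $|\phi_{n+j}|\ge\beta/2$ on an interval of length $\gg(1+|n|/N)/N$ about $m$, for $\gg N$ integers $j$. If $n$ has denominator $b$, then $\phi_{n+j}$ has a period $O(1/b)$. All three assertions now follow from the bound in (a).
\end{proof}

\subsection{Information}
For a finite partition $\mathcal A$ of a probability space, let $I_{\mathcal A}$ be minus the logarithm of the probability of the cell containing a given point.

\begin{lem}\label{lem:info}
Let $t>0$.
\begin{enumerate}[(a)]
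\item If $A\cap\mathcal G$ meets at most $K$ cells of $\mathcal B$ for each $A\in\mathcal A$, then $I_{\mathcal B}\le I_{\mathcal A}+\log K+t$ on $\mathcal G$, outside probability $e^{-t}$.
\item If $\mathcal A$ and $\mathcal B$ refine $\mathcal C$, then $I_{\mathcal A\vee\mathcal B}+I_{\mathcal C}\le I_{\mathcal A}+I_{\mathcal B}+t$ outside probability $e^{-t}$.
\end{enumerate}
\end{lem}

\begin{proof}
Summing over cells shows that $1_{\mathcal G}\exp(I_{\mathcal B}-I_{\mathcal A})$ has mean at most $K$, and that $\exp(I_{\mathcal A\vee\mathcal B}+I_{\mathcal C}-I_{\mathcal A}-I_{\mathcal B})$ has mean at most $1$.
\end{proof}

\section{Codes}\label{sec:codes}

A \emph{code} consists of an integer $c$, numbers $\delta,\rho>0$, and the following finite data.
\begin{itemize}
\item Disjoint bounded intervals $I_a$ with union $U$, and lattices $c\Z^2\subset\Gamma_a\subset\Z^2$ with $\Gamma_1=c\Z^2$. A point $z\in\Z^2$ with position in $I_a$ has \emph{colour} $\gamma=(a,z+\Gamma_a)$.
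\item For each colour $\gamma=(a,\cdot)$, a vector observable $Y_\gamma$. Its weights are supported on $\Z^2\times U\times\R$, are $\Gamma_b$-periodic for $x\in I_b$, and vanish for $x$ within $\delta$ of $I_a$. In each component they are permuted by $\Gamma_a$.
\end{itemize}
Let $\phi$ be the profile of $Y_\gamma$. For $z=(n,m)$ put $\varphi_z(t)=\phi_n(m-t/N)$, and let $\varphi_z^1$ be its first component. The code \emph{works at $N$} if, for every $\gamma=(a,\cdot)$ and every $z$ of colour $\gamma$:
\begin{enumerate}
\item[(C1)] if $|\phi_{n'}(m')-\varphi_z(0)|\le\delta$, then $|n'|\le N/\delta$ and there is $(n',m'')\in z+\Gamma_a$ with $|m'-m''|\le\rho/N$;
\item[(C2)] $|\varphi^1_z(t)|\ge2\delta$ and $|\partial_t\varphi_z^1(t)|\ge\delta$ for $|t|\le6\rho$.
\end{enumerate}

\begin{prop}\label{prop:code}
Given $f_1,\dots,f_k$ and $\delta_0$, there is a finite list of codes with the same $c$, one of which works at each large $N$ with $\max_i|\mathcal D_N(f_i)|\ge\delta_0$.
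\end{prop}

\begin{proof}
Take a sequence of $N$ with $\mathcal D_N(f)\ge\delta_0$; for the other sign, change the signs of $\mathcal D$ and $A_w$ below. We construct a code that works along a subsequence, and whose $c$ may be replaced by any multiple. All choices are made from fixed countable families. This suffices, since otherwise we could choose $N_j\to\infty$ at which none of the first $j$ codes works. We pass to subsequences freely.

\emph{Step 1: A variational formula.} Let $\mathcal T=\Q^2/\Z^2$. A \emph{pattern} is a step function $x\mapsto F_x$ with rational jumps, whose values are finite subgroups of $\mathcal T$ or the empty set. It defines
\[
w(\tau,x,y)=f(x,y)1_{F_x}(\tau)/|F_x|,
\]
which is read as $0$ if $F_x=\emptyset$. For such $w$, and for its products with cut-offs in $x$, put $\|w\|=\sum_\tau\iint|w|$ and $\mathcal D(w)=\lim_Ne^{\|w\|}\E Y_w-1$. Let $\Psi_w(\tau,x,y)$ be the limit of
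\[
\E[Y_w^{(n)}\mid P(n)=m-y/N]-\E Y_w,\qquad(n,m)\in\tau,\quad n/N\to x,
\]
where $Y_w^{(n)}$ omits the factors with first coordinate $n$. As in Lemma \ref{lem:profile}, $\Psi_w$ exists along a subsequence and is Lipschitz in $(x,y)$, uniformly in $\tau$. Pairwise independence and Bessel's inequality give
\begin{equation}\label{eq:Psi}
|\Psi_w-\Psi_{w'}|\le2\|w-w'\|,\qquad\sum_\tau\iint\Psi_w^2\ll_f1 .
\end{equation}
Put $A_w(\emptyset,x)=0$ and
\[
A_w(F,x)=-e^{\|w\|}\avg_{\tau\in F}\int f(x,y)\Psi_w(\tau,x,y)\,dy .
\]
If two patterns differ only on $E$, then
\begin{equation}\label{eq:var}
\mathcal D(w')-\mathcal D(w)=\int_E\bigl(A_w(F'_x,x)-A_w(F_x,x)\bigr)dx+O_f(|E|^2).
\end{equation}
Indeed, the product of the factors of $Y_w$ with $x\in E$ is $1-\sum w$, up to an error of mean $O(|E|^2)$. Condition on each point of this sum, and use \eqref{eq:Psi}.

\emph{Step 2: An almost optimal pattern.} Put $\pi(\emptyset)=0$ and $\pi(F)=\ell(1+|F|^{-1/2})$. Fix $\ell>0$ so small that the supremum of $\mathcal D(w)-\int\pi(F_x)\,dx$ exceeds $\delta_0/2$. Let $K$ be large, and take a pattern sufficiently close to the supremum. Then $\|w\|\gg1$. By \eqref{eq:var}, for $x$ outside a set of measure $1/K$, no change of $F_x$ increases $A_w(F_x,x)-\pi(F_x)$ by more than $\ell K^{-1/2}/8$.

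For such $x$ with $F_x\neq\emptyset$ we have $A_w(F_x,x)\ge\ell/2$. By \eqref{eq:Psi}, those with $|F_x|>K$ have measure $O(1/K)$. The others satisfy
\[
A_w(F_x,x)-A_w(F,x)\ge\ell K^{-1/2}/8\qquad\text{for all }F\supsetneq F_x .
\]
Cover them by disjoint short intervals $I_a$, on which $F_x=F_a$ is constant and both inequalities hold with half the margin. Let $w_a$ be $w$ times a smooth cut-off, supported in the interiors of the $I_b$ and away from $\bar I_a$, with $\|w-w_a\|\ll1/K$. Since $K$ is large, \eqref{eq:Psi} gives
\begin{equation}\label{eq:strict}
A_{w_a}(F_a,x)>0,\qquad A_{w_a}(F_a,x)>A_{w_a}(F,x)\qquad(x\in\bar I_a,\ F\supsetneq F_a).
\end{equation}

\emph{Step 3: The tests.} Let $Y$ be the average of the $Y_w$ over the translates $w$ of $w_a$ by $F_a$. Let $\phi$ be its profile, and $\Psi(\tau,x,y)$ the limit of $\phi_n(m-y/N)$. For $x\in\bar I_a$ the function $\Psi(0,x,\cdot)$ is not identically zero, by \eqref{eq:strict}, and it tends to zero at infinity, by Lemma \ref{lem:profile}(c). So it and its derivative are both non-zero at some rational $y_0$. After subdividing the intervals, the vertical translate of $Y$ by $y_0$ satisfies (C2), with a common $\rho$, for the points in $F_a$.

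A \emph{test} is obtained from $Y$ by replacing each weight $w$ by
\[
w(h\cdot\tau+\tau_0,\,x,\,hy+Q(x)),\qquad h\cdot(n,m):=(n,hm).
\]
Here $\tau_0\in\mathcal T$, the polynomial $Q$ is rational, and $h$ is a positive integer congruent to $1$ modulo every $|F_b|$. These weights are $F_b$-periodic on $I_b$ and are permuted by $F_a$.

We claim that finitely many tests give (C1) for the points in $F_a$. If not, we find integers $n$ with $n/N\to x\in\bar I_a$, and $(n',m')$ violating the conclusion of (C1), such that the profile of every test has the same limit at $(n,0)$ and at $(n',m')$. In particular $\phi_{n'}(hm'-y_0/N)\to\Psi(0,x,y_0)\ne0$ for each $h$. By Lemma \ref{lem:profile}(c), $n'/N$ and the denominator of $n'$ are bounded, and two of the numbers $hm'$ are within $1/N$ of each other mod $1$. Hence $m'$ is within $O(1/N)$ of a rational of bounded denominator. So $(n',m')$ has a limit $(\tau',x',y')$, and
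\[
\Psi(h\cdot\tau'+\tau_0,x',hy'+Q(x'))=\Psi(\tau_0,x,Q(x))\qquad\text{for all }h,\tau_0,Q .
\]
Letting $h\to\infty$ gives $y'=0$. Varying $Q$ gives $x'=x$. Varying $\tau_0$ shows that $\Psi(\cdot,x,y)$ is invariant under the group $F$ generated by $F_a$ and $\tau'$. Then $A_{w_a}(F,x)=A_{w_a}(F_a,x)$, so $\tau'\in F_a$ by \eqref{eq:strict}. This is a contradiction.

\emph{Step 4: Normalisation.} Regard each $F_a$ as a lattice containing $\Z^2$. Superimpose finitely many horizontal translates of the whole system, so that some interval lies in a translate of every $I_a$. Where intervals overlap, intersect their lattices and concatenate their tests. Then (C1) and (C2) persist, and one interval carries the lattice $\bigcap_aF_a$.

A rational map $(n,m)\mapsto(r_1n,r_2m+r_3n)$ takes this lattice to $c\Z^2$. It induces a rational automorphism of $\mathcal P$, which preserves $\E$, and it only rescales $x$ and $y$. For all sufficiently divisible $c$, the lattices and the supports of the weights now lie in $\Z^2$. Translating the tests by $\Z^2$ gives observables for all colours.
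\end{proof}

\section{Labels modulo a large prime}\label{sec:labels}

\subsection{Conventions}
A small $\sigma>0$, depending only on the list of codes, will be fixed in Proposition \ref{prop:cover}. Suppose that Proposition \ref{prop:key} fails for $\kappa_0=\sigma/4$ along a sequence $M\to\infty$. For each power of two $N$ in the range, fix a code from the list that works at $N$. Put
\[
Z=(\log M)^{1+\sigma/8},\qquad L_0=Z^{\sigma/(4d+4)} .
\]
Let $P$ be uniform in $\mathcal P/c\mathcal P_\Z$, and let $p$ be an independent random prime in $[Z,2Z]$.

We call a quantity \emph{negligible}, and denote it by $\eps$, if it is $O(Z^{-\kappa})$ for some $\kappa>0$. Thresholds $\eps$ in definitions are fixed in turn, each with $\kappa$ small enough for the applications of Markov's inequality that follow. Other parameters, such as $\eta$, $\beta$ and $T$, stay fixed as $M\to\infty$. Unless stated otherwise, constants depend only on the codes. The basic fact is that
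\begin{equation}\label{eq:sieve}
\PP(p\mid j)\ll Z^{-1}\log(2+|j|)\qquad(j\in\Z\setminus\{0\}),
\end{equation}
and that $Z^{-1}\log M$ is negligible.

From now on a \emph{point} is $z=(n,m+c\mu/p)$ with $n,m,\mu\in\Z$. Its \emph{label} is $\lambda=(n,\mu)\bmod p$. Its colour and the function $\varphi_z$ are those of $(n,m)$. There are $p$ points per unit area on average.

We identify a polynomial $R$ over $\F_p$ of degree at most $d$ with its graph in $\F_p^2$. Then $Y_\gamma(P-cR/p)$ is the observable evaluated on the points whose labels lie on $R$. Define the \emph{score} of $\lambda=(\nu,\mu)$ by
\[
S_\lambda(P)=\avg_{R\ni\lambda}Y_\gamma(P-cR/p)-\avg_RY_\gamma(P-cR/p).
\]
We suppress the colour from the notation. Orthogonality gives $\sum_\lambda|S_\lambda|^2\ll p$. The \emph{terms} of $\lambda$ are the vectors $\phi_n(P(n)-c\mu/p)$, for $n\in\Q$ with $n\equiv\nu\bmod p$.

Fix a large $C_*$ and let $\Omega=[-C_*,C_*]^2$. Let $\#_\lambda$ be the number of points in $\Omega$ with label $\lambda$. Call $\lambda$ \emph{clean} if $\#_\lambda\le1$ and, for each colour, $S_\lambda$ is within $\eps$ of the largest term while every other term is at most $\eps$. Put
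\[
b(P)=\sum_{\lambda\text{ not clean}}(1+\#_\lambda)^2+\Bigl|\sum_\lambda\#_\lambda-p|\Omega|\Bigr|+p\sum_\gamma\Bigl|\avg_RY_\gamma(P-cR/p)-\E Y_\gamma\Bigr| .
\]

\begin{lem}\label{lem:b}
The mean of $b(P)/p$ is negligible.
\end{lem}

\begin{proof}
Write $Y_\gamma=\sum_{\xi\in\Z^{d+1}}\hat Y(\xi)e^{2\pi i\xi\cdot P/c}$. Its Lipschitz constant is $N^{O(1)}$, so $\sum|\hat Y(\xi)|^2\log(2+|\xi|)\ll\log M$. By \eqref{eq:sieve}, the non-zero frequencies divisible by $p$ carry negligible $L^2$ mass on average. This deals with the last part of $b$. The middle part has mean $O(p^{1/2})$.

The score retains exactly the $\xi$ that are congruent mod $p$ to a non-zero multiple of $(1,\nu,\dots,\nu^d)$. Each $\xi$ is retained for at most one $\nu$. If a retained $\xi$ is not proportional to any $(1,n,\dots,n^d)$, then $p$ divides a non-zero minor $\xi_i\xi_{j+1}-\xi_{i+1}\xi_j$. Let $\Sigma_\lambda$ be the sum of the terms of $\lambda$. Lemma \ref{lem:profile}(a) and \eqref{eq:sieve} show that $p^{-1}\sum_\lambda|S_\lambda-\Sigma_\lambda|^2$ has negligible mean.

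Replacing $P(t)$ by $P(t+cj)$, $0\le j<p$, changes $Y_\gamma$ by $O(p/N)$ in $L^2$ and permutes the classes $\nu$ transitively. So the terms of each label have total variance $O(1/p)$. By Lemma \ref{lem:max}, the expected number of labels at which $\Sigma_\lambda$ is not close to its largest term, or has two large terms, is $O(p^{4/5})$. Finally, $\sum_\lambda\#_\lambda(\#_\lambda-1)$ has bounded mean.
\end{proof}

\subsection{Pencils and flaws}
Let $\Theta$ be a Lipschitz function with values in $[0,1]$, equal to $1$ within $\delta/2$ of $\{\varphi_z(0)\mid z\text{ of colour }\gamma\}$ and to $0$ beyond distance $\delta$. Let $H_\lambda$ be the sum of $\Theta$ over the terms of $\lambda$. By (C1), each non-zero summand comes from a point in $\Omega$ with label $\lambda$, in the coset of $\gamma$, and with $|y|\le\rho$. Since $\Theta$ vanishes near $0$ and $\sum|S_\lambda|^2\ll p$, the error $D_\lambda=\Theta(S_\lambda)-H_\lambda$ satisfies
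\begin{equation}\label{eq:D}
\sum_\lambda D_\lambda(P)^2\ll b(P)+\eps p .
\end{equation}

Fix a small $\vartheta_1$ and a much smaller $\vartheta$. A \emph{level} is a number $L=(1+\vartheta)^jL_0\le M^{1/2}$ with $j\ge0$. We measure distances by $\|(x,y)\|_L=(L^2x^2+y^2)^{1/2}$. A \emph{node} consists of a colour $\gamma=(a,\cdot)$, a label $\lambda$, and a point $(x,y)$ of a grid of small fixed $\|\cdot\|_L$-mesh, with $x\in I_a$ and $|y|\le(1+2\vartheta)L$. Its \emph{pencil} is the family
\[
Q(t)=y\bigl(1-\vartheta_1(t-x)^2\bigr)+\vartheta L\sum_{j=1}^dq_j(t-x)^j+s .
\]
Here $s$ is uniform in $[-4\rho,4\rho]$, and the $q_j$ are independent with a fixed smooth density on $[-1,1]$. All pencils lie well inside $B(C_1L)$ for a suitable $C_1$.

If $|t|\le C_*$ and $|t-x|\ge\delta$, then $|Q(t)|\le(1-\vartheta)L$, and $Q(t)$ has density $O(1/L)$. To a coloured point with $|y|\le(1+\vartheta)L$ we assign the nearest node with the same colour and label. We take the mesh so small that the height of the point for $P\oplus Q$ is within $\rho$ of $-s$.

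Fix a smooth $\psi$ supported in $[-4\rho,4\rho]$, equal to $1$ on $[-2\rho,2\rho]$, with $\int\psi=0$. Let $\langle G\rangle$ be the mean of $\psi(s)G(P\oplus Q)$ over the pencil. A point $(x',y')$ with label $\lambda$ and $|x'|\le C_*$ contributes $O(\chi)$ to $\langle H_\lambda\rangle$, where
\[
\chi=\frac{1\bigl[\,|y'-y|\le C_1(1+L|x'-x|)\,\bigr]}{1+L|x'-x|}.
\]
The \emph{flaws} of $P$ at level $L$ are:
\begin{enumerate}
\item[(F1)] nodes with $|\langle D_\lambda\rangle|>\eps$;
\item[(F2)] nodes at which the sum of the $\chi$, with the largest omitted, exceeds $\eps$;
\item[(F3)] points with $|x|\le C_*$ and $|y|\le2L$ whose label is not clean for $P\oplus Q$, for more than a proportion $\eps$ of the $Q\in y+B(C_1L)$ with $|Q(x)-y|\le C_*/2$.
\end{enumerate}
An unflawed point is \emph{isolated}: it is at distance $\gg1$ from all other points with its label.

We call $P$ \emph{regular} if the following hold at every level.
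\begin{enumerate}
\item[(R1)] The mean of $b(P\oplus Q)$ over $Q\in B(2C_1L)$ is at most $\eps p$.
\item[(R2)] There are at most $\eps pL$ flaws.
\item[(R3)] In $[-C_*,C_*]\times[-2L,2L]$ each label occurs at most $\eps L$ times, and the number of points in any subrectangle is $p$ times its area, up to $\eps pL$.
\end{enumerate}

\begin{lem}\label{lem:regular}
$P$ is regular outside negligible probability. At each level, the expected number of flaws is at most $\eps ZL$.
\end{lem}

\begin{proof}
(R1) follows from Lemma \ref{lem:b} and the maximal ergodic theorem for $\R^{d+1}$. The number of flaws (F3) is bounded in terms of the mean of $b$ by Fubini's theorem.

For (F1), write $\langle G\rangle=L^{-d}\int h(Q)G(P\oplus Q)\,dQ$. For two nodes, integrate first in $Q(x)$ and $Q(x')$, and use $\int\psi=0$ in each variable. This gives $\int hh'\ll L^d(1+L|x-x'|)^{-3}$. The integral vanishes unless $|y-y'|\ll1+L|x-x'|$. By Schur's test,
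\[
\sum_{\text{nodes}}\langle D_\lambda\rangle^2\ll L\avg_{Q\in B(C_1L)}\sum_{\gamma,\lambda}D_\lambda(P\oplus Q)^2,
\]
and we apply \eqref{eq:D}.

For (F2), use Lemma \ref{lem:max} with $v\asymp\log L/(pL)$ and $v'\ll1/p$. There are $O(p^2L^2)$ nodes, so the expected number of these flaws is $O((pL)^{5/6})$. After division by $pL$ this is summable over the levels.

By the fourth factorial moment, a given label occurs more than $L/\sqrt{L_0}$ times with probability $O(L_0^2p^{-4})$. This may be summed over the $p^2$ labels and the $O(\log M)$ levels. The rest of (R3) follows from Chebyshev's inequality on a net of rectangles.
\end{proof}

\section{A rigidity result}\label{sec:rigid}

The \emph{$L$-box} is $U\times[-L,L]$. Define a pseudometric by
\[
d_L(P,P')^2=\frac1{pL}\min\Bigl(\sum_{z\leftrightarrow z'}\|z-z'\|_L^2+\#\{\text{unmatched points}\}\Bigr).
\]
The minimum is over partial matchings, preserving label and colour, between the points of $P$ and of $P'$ in the $L$-box. Here $z-z'$ is the difference of the coordinates $(x,y)$.

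If $P,P'$ are regular, then at \emph{every} node
\begin{equation}\label{eq:scores}
\avg_{Q\in\text{pencil}}|S_\lambda(P\oplus Q)-S_\lambda(P'\oplus Q)|\ll d_L(P,P')+\eps .
\end{equation}
Indeed, only points in the $L$-box enter the scores. A point whose label is not $\lambda$ enters for a proportion $O(1/(pL))$ of the pairs $(Q,R)$. The points with label $\lambda$ contribute $O(\eps)$ by (R3).

\begin{lem}\label{lem:match}
Let $z$ be an unflawed point of $P$ whose node is unflawed for both $P$ and $P'$. Suppose that the left side of \eqref{eq:scores} at this node is at most $\eta$, with $\eta$ small. Then $P'$ has a point $z'$ with the same label and coset such that $\|z-z'\|_L\ll1$. If $z'$ is unflawed, then $\|z-z'\|_L\ll\eta$.
\end{lem}

\begin{proof}
The point $z$ contributes $\gg1$ to $\langle H_\lambda\rangle$, and by (F2) the other points contribute $O(\eps)$. By (F1) and the hypothesis, $\langle H_\lambda\rangle\gg1$ also for $P'$. By (F2) again, a single point $z'$ is responsible. It has $\chi\gg1$, so $\|z-z'\|_L\ll1$. Its height $t'$ for $P'\oplus Q$ satisfies $|t'|\le\rho$ on a part of the pencil of measure $\gg1$.

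Let $t$ be the height of $z$ for $P\oplus Q$. If $z'$ is unflawed, then $\lambda$ is clean for both polynomials on nearly all of this part. There the two scores are $\varphi_z(t)+O(\eps)$ and $\varphi_z(t')+O(\eps)$, by (C2) and Lemma \ref{lem:profile}(b). By (C2) and Markov's inequality, $t'-t\ll\eta$ on a set of measure $\gg1$. Since
\begin{equation}\label{eq:affine}
t'-t=(y'-y)-\vartheta q_1L(x'-x)+O(1/L),
\end{equation}
the claim follows.
\end{proof}

Together with \eqref{eq:scores}, (R2), (R3) and isolation, this proves the following.

\begin{prop}\label{prop:extend}
If $P,P'$ are regular and $d_L(P,P')\le\eta$ with $\eta$ small, then all but $\eps pL$ of their points in the $(1+\vartheta)L$-box can be matched with $\|z-z'\|_L\ll\eta$.
\end{prop}

Write $W(z)=(W_1,W_2)=(L(x'-x),y'-y)$ for the displacement, with $W=0$ at unmatched points, and put
\[
\Delta_Q(z)=W_2(z)-L^{-1}Q'(x)W_1(z).
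\]
For points $z$ of colour $\gamma$ and $\zeta$, let $K_Q(z,\zeta)$ be the derivative of the first component of $Y_\gamma(P\oplus Q-cR/p)$ with respect to the height of $\zeta$, averaged over the $R$ through both labels. Set it to zero if the labels have the same first coordinate. It is bounded, and it vanishes unless the positions differ by at least $\delta$.

\begin{lem}\label{lem:linear}
Let $P,P'$ be regular. Let $Q$ range over a set in $B(O(L))$ for which all but $\eps pL$ of the points entering the scores are matched with $|W|\ll\eta$. Then, for matched $z$ with $t=y-Q(x)\in[-5\rho,5\rho]$,
\begin{equation}\label{eq:linear}
\partial_t\varphi^1_z(t)\,\Delta_Q(z)=\frac1p\sum_\zeta K_Q(z,\zeta)\Delta_Q(\zeta)+O(\eta^2),
\end{equation}
apart from a negligible proportion of the pairs $(z,Q)$.
\end{lem}

\begin{proof}
By (R1) we may assume that $b\le\eps p$ for $P\oplus Q$ and $P'\oplus Q$, that the label $\lambda$ of $z$ is clean for both, and that at most $\eps p$ unmatched points enter. The difference of the first components of the scores is then the left side of \eqref{eq:linear}, up to $O(\eta^2)$. On the other hand, expand $Y_\gamma$ by Taylor's formula for each $R\ni\lambda$. If $R$ carries $k$ points, the remainder is $O(k^2\eta^2)$. The mean of $k^2$ is bounded, because the values of $R$ at three distinct residues are independent. The linear term gives the right side. The averages over all $R$ agree up to $\eps$, by the bound on $b$.
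\end{proof}

Give each point mass $1/(pL)$. By \eqref{eq:affine}, $W(z)$ is recovered from $\Delta_Q(z)$ by integrating over the pencil against a bounded function. Hence
\begin{equation}\label{eq:compact}
\|W-\mathcal KW\|_2\ll\eta^2\qquad\text{on the }(1+\vartheta)L\text{-box},
\end{equation}
where $\mathcal K$ has a bounded kernel that depends only on $P$.

\begin{prop}\label{prop:double}
There are $\eta_0,D$, depending only on the codes, with the following property. For regular $P$ and $\eta\le\eta_0$, the regular $P'$ with $d_L(P,P')\le\eta$ are covered by $D$ sets of $d_{(1+\vartheta)L}$-diameter at most $\eta/4$.
\end{prop}

\begin{proof}
The Hilbert--Schmidt norm of $\mathcal K$ is bounded. So the image of a ball of radius $O(\eta)$ is covered by boundedly many balls of radius $\eta/20$. Now use \eqref{eq:compact} and compose the matchings.
\end{proof}

Write $d=d_{L_0}$ when two polynomials are its arguments. Since $d_L\le2d_{(1+\vartheta)L}+\eps$, the regular set is a doubling space for $d$ at every fixed radius below $\eta_0$.

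\begin{prop}\label{prop:cover}
For a suitable $\sigma$ and every fixed $\eta$, the regular set is covered by $\exp(O(Z^{1-3\sigma/4}))$ sets of $d$-diameter at most $\eta$.
\end{prop}

\begin{proof}
By doubling it suffices to take $\eta=\eta_0$. Let $\beta$ be small, and let $\sigma$ be given by Lemma \ref{lem:sample} with $K=2|\Omega|$. Cover $B(C_1L_0)$ by $O(Z^{\sigma/4})$ cubes of side $\beta$. For each centre $Q_0$, let $A$ be the set of labels that occur exactly once in $\frac34\Omega$ for $P\oplus Q_0$. For each weight of the code, record the class of $A$ with that weight, or record that $|A|>Kp$. The number of records is as claimed.

Let $P,P'$ be regular with the same record. Take $Q$ such that $b\le\eps p$ for $P\oplus Q$ and $P'\oplus Q$. For all but $O(\beta p)$ of the points $z$ of $P$ with $|y-Q(x)|\le5\rho$, the two scores at the label of $z$ differ by $O(\beta)$, unless a point with that label enters one of them. By (R3), this last event occupies a negligible part of each pencil. So Lemma \ref{lem:match} applies with $\eta=\sqrt\beta$ to all but a proportion $O(\sqrt\beta)$ of the points. Hence $d(P,P')\ll\beta^{1/4}$.
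\end{proof}

\section{Deformation fields}\label{sec:fields}

Let $N$ be uniform among the $\lfloor Z^{1-\sigma/2}\rfloor$ largest powers of two below $M$. Let $n_1$ be uniform among the integers for which $x_1=n_1/N$ lies in the second quarter of $I_1$. Put
\[
n_2=n_1+\lfloor N|I_1|/4\rfloor,\qquad x_2=n_2/N,\qquad u(x)=(x-x_1)(x-x_2).
\]
For a large power of two $T$, consider
\[
P^\pm=P\oplus(\pm T^2L_0u)\ \text{ at scale }N,\qquad P^{(l)}=P(\,\cdot+n_l)\ \text{ at scale }N/T\quad(l=1,2).
\]
Each of these is uniformly distributed. Let $d^\pm$ and $d^{(l)}$ be the pull-backs of $d$ under the four maps. Let $\mathcal G$ be the set on which $P$ and its four images are regular. In the coordinates of $P$, the box of $P^{(l)}$ has width $O(1/T)$ and height $2TL_0$. It lies over $I_1$, where the colour determines the class mod $c$.

\begin{prop}\label{prop:coords}
For each $\beta>0$ there is an integer $C_0$ such that, for all large $T$ and all $\beta'>0$, the following holds for some arbitrarily small $\eta$ and infinitely many $M$. With probability at least $1-\beta$, there are integers $k_1,\dots,k_{C_0}\in[-C_0,C_0]$ and a map
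\[
\omega:\{P'\in\mathcal G\mid d(P,P')\le\eta\}\to\R^{C_0}
\]
such that, for all $P',P''$ in its domain,
\begin{align}
d^{(l)}(P',P'')&\le C_0\max_i|\omega_i(P')-\omega_i(P'')|+\beta'\eta,\label{eq:thin}\\
\max_iT^{\pm k_i}|\omega_i(P')-\omega_i(P'')|&\le C_0\,d^\pm(P',P'')+\beta'\eta .\label{eq:shear}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: Two estimates.} Let $\bar K(z,\zeta;t,t')$ be the mean of $K_0(z,\zeta)$ over all $P$ for which $z,\zeta$ have heights $t,t'$. If $z,\zeta$ have first coordinates $n,n'$, these $P$ form a coset of the polynomials vanishing at $n$ and $n'$. The average over $R$ in $K_0$ is an average over the $p$-torsion of the corresponding torus. By \eqref{eq:sieve}, as in Lemma \ref{lem:b}, $K_Q-\bar K$ is negligible in mean square.

Fix a smooth probability density $\theta$ on $[-\rho,\rho]$ and put
\[
k(z,\zeta)=\iint\frac{\theta(t)}{\partial_t\varphi_z^1(t)}\bar K(z,\zeta;t,t')\,dt\,dt' .
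\]
This kernel is bounded, does not depend on $P$, and is invariant under the shears by $c\mathcal P_\Z$.

For the rest of the proof, divide heights and polynomials $Q$ by $L_0$, and give each point mass $1/(pL_0)$. Let $k',k''$ each be $k$ or its transpose. Let $g(x,y)$ be bounded and compactly supported, with $\int g\,dy=0$ for every $x$. Then, for $\zeta',\zeta''$ in any fixed box,
\begin{equation}\label{eq:anchors}
\E\iint\Bigl|\int k'(z,\zeta')k''(z,\zeta'')g(x,y)\,dz\Bigr|^2d\zeta'\,d\zeta''\le\eps .
\end{equation}
To see this, expand the square and unfold the sum over quadruples of points into orbits of $c\mathcal P_\Z$. On an orbit with four distinct first coordinates, the kernels are constant and the four heights are distributed by Lebesgue measure. Such orbits contribute zero. The other quadruples contain a repeated point and contribute $O(1/(ZL_0))$.

\emph{Step 2: The limiting equation.} Take an ultraproduct over $M$, with the Loeb measures \cite{Cutland} on the data $(p,N,n_1,P)$ and on the points. For almost every datum, $P$ is regular and the errors of Step 1 vanish on every bounded box. Fix such a datum.

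Let $\mathcal H_0$ be spanned by the functions $g(x)\int k'(z,\zeta)h(\zeta)\,d\zeta$, with $g,h$ bounded and $h$ of bounded support. By \eqref{eq:anchors}, the conditional expectation given $(x,y)$ of a product of two elements of $\mathcal H_0$ does not depend on $y$. Let $\mathcal H$ be the completion of $\mathcal H_0$ in $L^2$ of a slab of unit height. We regard it as a space of functions of $x\in U$ with values in a Hilbert space. Multiplying elements of $\mathcal H_0$ by functions of $y$ gives an isometric embedding of $L^2(\R;\mathcal H)$ into the functions on points. The kernel $k$ is Hilbert--Schmidt on each box, and it and its adjoint have range in $\mathcal H$. It therefore acts by integration in $y$ followed by a compact operator $\mathsf k$ on $\mathcal H$. The space $E=\ker(1-\mathsf k)$ is finite-dimensional and consists of bounded functions.

Let $\eta_j\to0$, and let $P_j'$ be regular with $d(P,P_j')\le\eta_j$. By repeated use of Proposition \ref{prop:extend}, the displacements divided by $\eta_j$ are bounded on each box. By \eqref{eq:compact}, a subsequence converges in $L^2_{\rm loc}$ to a field $W$. Multiply \eqref{eq:linear} by $g(Q)\theta(t)/\partial_t\varphi_z^1(t)$, with $g\in C_c^\infty(\mathcal P)$, and integrate over $Q$. In the limit, with $\zeta$ at $(x',y')$ and $\boldsymbol\delta$ the Dirac mass,
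\[
\int g\,\boldsymbol\delta(y-Q(x))\Delta_Q(z)\,dQ=\int k(z,\zeta)\int g\,\boldsymbol\delta(y-Q(x))\boldsymbol\delta(y'-Q(x'))\Delta_Q(\zeta)\,dQ\,d\zeta .
\]
The right side lies in $L^2(\R;\mathcal H)$. Varying $g$, we see that $W_1,W_2\in L^2_{\rm loc}(\R;\mathcal H)$. Integration in $y$ then gives
\begin{equation}\label{eq:field}
\Delta_Q:=W_2(x,Q(x))-Q'(x)W_1(x,Q(x))\in E\qquad\text{for almost every }Q .
\end{equation}
Let $\mathcal V$ be the space of solutions of \eqref{eq:field}. We have shown that, on each fixed box, the displacement of any regular $P'$ with $d(P,P')\le\eta$ lies within $o(\eta)$ of $\mathcal V$ as $\eta\to0$.

\emph{Step 3: The fields are polynomial.} Regard $Q\mapsto\Delta_Q$ as a distribution with values in $E$. For almost every $x$, its value at $x$ is annihilated by $\partial_{Q_1}\partial_{Q_2}$ whenever $Q_1(x)=Q_2(x)=0$. These operators generate the square of the ideal of the line $\mathbb C(1,x,\dots,x^d)$. Choose two disjoint finite sets of such $x$, on each of which evaluation is injective on $E$. For each set, the product of these ideals annihilates $\Delta_Q$. The two products have only the origin as a common zero. By the Nullstellensatz, $\Delta_Q$ is a polynomial in $Q$ of bounded degree. Hence $\mathcal V$ is finite-dimensional, and $W_1,W_2$ are polynomials in $y$ with bounded coefficients.

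\emph{Step 4: The quadratic shear.} The translations $Q\mapsto Q+su$ act on $\mathcal V$ as $e^{s\mathcal N}$, with $\mathcal N$ nilpotent and
\[
\mathcal N^jW=\bigl(u^j\partial_y^jW_1,\ u^j\partial_y^jW_2-ju^{j-1}u'\partial_y^{j-1}W_1\bigr).
\]
Let $\|\cdot\|$ be the $L^2$ norm on $U\times[-1,1]$. By isolation, $d^\pm$ corresponds to the norm $\|e^{\pm T^2\mathcal N}W\|$. The distance $d^{(l)}$ is bounded by the $L^2$ norm $\|W\|_{(l)}$ of $(TW_1,W_2/T)$ on the region $|x-x_l|\ll1/T$, $|y|\le T$.

Let $v,\mathcal Nv,\dots,\mathcal N^av$ be a Jordan chain. From $\mathcal N^{a+1}v=0$ we get $\deg_yv_1\le a$ and
\[
u\,\partial_y^{a+1}v_2=(a+1)u'\,\partial_y^av_1 .
\]
On the region above, $u\ll1/T$ and $|u'|\asymp1$. So $\partial_y^jv_1\ll T^{a-1-j}$ and $\partial_y^jv_2\ll T^{a+1-j}$ there, and consequently
\begin{equation}\label{eq:weights}
\|\mathcal N^jv\|_{(l)}\ll T^{a-2j}.
\end{equation}
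In this step constants depend on the datum, but not on $T$.

A Jordan basis makes $\mathcal V$ a representation of $\mathrm{SL}(2,\R)$ in which $e^{s\mathcal N}=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $h=\mathrm{diag}(T,T^{-1})$ multiplies $\mathcal N^jv$ by $T^{2j-a}$. Call these exponents $k_i$. Let $\omega$ be the coordinate vector of $rh^{-1}W$, where $r=2^{-1/2}\left(\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right)$. By \eqref{eq:weights}, $\|W\|_{(l)}\ll|\omega|$. Next,
\[
e^{\pm T^2\mathcal N}=he^{\pm\mathcal N}h^{-1},\qquad e^{\mathcal N}=b_+r,\qquad e^{-\mathcal N}=b_-\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)r,
\]
with $b_\pm$ lower triangular. The matrices $hb_\pm h^{-1}$ and their inverses are bounded. Therefore $\|e^{\pm T^2\mathcal N}W\|\asymp\max_iT^{\pm k_i}|\omega_i|$.

Assign to $P'$ the coordinates of the element of $\mathcal V$ nearest to its displacement, padded with zeros. This gives \eqref{eq:thin} and \eqref{eq:shear} for all small $\eta$, with $C_0$ depending only on the datum. By countable additivity, one $C_0$ and then one $\eta$ serve outside Loeb measure $\beta/2$. The assertion is internal, so it transfers to finite $M$.
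\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{The entropy drop}
For each $p$, $N$ and $\eta$, partition the regular set into the Voronoi cells of a maximal $\eta$-separated subset for $d$, and add its complement as one more cell. Let $I_{N,\eta}$ be the information function, with $p$ fixed.

By $O(\log T)$ applications of Proposition \ref{prop:extend}, there is $C_2$ such that $d^\pm\le\eta T^{-C_2}$ implies $d\le\eta$ on $\mathcal G$, for small $\eta$. Put
\[
\eta_j=\eta T^{-C_2-j},\qquad\Phi_N=\frac1J\sum_{j=1}^JI_{N,\eta_j}.
\]

\begin{lem}\label{lem:drop}
For each $\beta>0$ there are $J,T,\eta$, with $J/T\le\beta$, such that for infinitely many $M$,
\begin{equation}\label{eq:drop}
\tfrac12\bigl(\Phi_N(P^+)+\Phi_N(P^-)\bigr)\ge\Phi_{N/T}(P^{(1)})+\tfrac12\log T
\end{equation}
with probability $1-O(\beta)$.
\end{lem}

\begin{proof}
Take $C_0$ from Proposition \ref{prop:coords}. We shall choose $J$ and then $T$, and take $\beta'=T^{-C_2-J}$. Condition on $p,N,n_1$. Call the cells of $I_{N,\eta/2}$ \emph{coarse}. On each coarse cell that contains a polynomial as in Proposition \ref{prop:coords}, fix $\omega$ and $\mathbf k=(k_i)$. We work on the intersection of these cells with $\mathcal G$.

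For $\mathbf v\in\Z^{C_0}$, refine each coarse cell by the grid in $\omega$ with sides $\eta_{v_i}$, and let $I(\mathbf v)$ be the information function. Write $\mathbf j=(j,\dots,j)$. We apply Lemma \ref{lem:info} cell by cell. The inequalities below hold outside total probability $\beta$, with $O(1)$ depending on $C_0,J,\beta$ but not on $T$.

A cell of $I_{N,\eta_j}(P^\pm)$ meets boundedly many coarse cells, by doubling. In each of them it meets $O(1)$ cells of $I(\mathbf j\pm\mathbf k)$, by \eqref{eq:shear}. Hence
\begin{equation}\label{eq:i1}
I_{N,\eta_j}(P^\pm)\ge I(\mathbf j\pm\mathbf k)-O(1).
\end{equation}

The grids are nested, so $I(\mathbf v)+I(\mathbf v')\ge I(\max(\mathbf v,\mathbf v'))+I(\min(\mathbf v,\mathbf v'))-O(1)$. At most $4J^2$ such exchanges sort the $2J$ vectors $\mathbf j\pm\mathbf k$ in every coordinate. The sorted list is $\mathbf 1,\mathbf 1,\mathbf 2,\mathbf 2,\dots,\mathbf J,\mathbf J$, except for at most $4C_0$ entries, and these are off by at most $C_0$ in each coordinate. Therefore
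\begin{equation}\label{eq:i2}
\sum_{j=1}^J\bigl(I(\mathbf j+\mathbf k)+I(\mathbf j-\mathbf k)\bigr)\ge2\sum_{j=1}^JI(\mathbf j)-4C_0^3\log T-O(1).
\end{equation}

Finally we claim that
\begin{equation}\label{eq:i3}
I(\mathbf j)\ge I_{N/T,\eta_j}(P^{(1)})+\log T-O(1).
\end{equation}
This is where the second zero of $u$ is used. By \eqref{eq:thin}, a cell $\mathcal B$ of $I(\mathbf j)$ has diameter $O(\eta_j)$ for both $d^{(1)}$ and $d^{(2)}$. Consider the $T$ translates
\[
\mathcal B\oplus\bigl(iKT\eta_j\,(x-x_1)\bigr),\qquad1\le i\le T .
\]
The $i$th translation moves a polynomial of $\mathcal G$ by $O(K\eta_j)$ in $d^{(1)}$. By isolation, it moves it by $\gg\min(1,iK\eta_j)$ in $d^{(2)}$, provided $\eta$ is small. For a large $K=O(1)$ the translates are thus disjoint, and they lie in a $d^{(1)}$-ball of radius $O(\eta_j)$ about any $P\in\mathcal B$.

Except for cells of negligible total probability, at least half of the mass of these translates has regular image at scale $N/T$. The regular part of the ball then has probability at least $T\,\PP(\mathcal B)/2$. By doubling, the ratio of this probability to that of the Voronoi cell of $P^{(1)}$ has mean $O(1)$. Markov's inequality gives \eqref{eq:i3}.

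Combining \eqref{eq:i1}--\eqref{eq:i3}, the two entropy terms in \eqref{eq:drop} differ by at least $(1-2C_0^3/J)\log T-O(1)$. Take $J=8C_0^3$ and then $T$ large.
\end{proof}

\subsection{Iteration}
Split the scales of Section \ref{sec:fields} into geometric progressions of ratio $T$. On one of them, say $N_i=N_0T^{-i}$ with $0\le i\le r$ and $r\asymp_TZ^{1-\sigma/2}$, Lemma \ref{lem:drop} holds on average over $i$.

Let $P_r$ be uniform. For $i=r-1,\dots,0$ choose independently an integer $n_1$ for the scale $N_i$ and a random sign. Define $P$ by $P^{(1)}=P_{i+1}$, and put $P_i=P^\pm$. Each $P_i$ is uniform and independent of all these choices. Write $\Phi_i=\Phi_{N_i}(P_i)$.

The steps at which \eqref{eq:drop} fails are controlled by the next lemma.

\begin{lem}\label{lem:bridge}
There is $C_3$, depending only on the codes, such that for $a<b$,
\begin{equation}\label{eq:bridge}
\Phi_b\le\Phi_a+C_3(b-a)\log T
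\end{equation}
outside probability $JT^{a-b}+\eps$.
\end{lem}

\begin{proof}
Put $g=b-a$. Given the choices, $P_b$ is a fixed function of $P_a$. In the coordinates of $P_a$, its box is a region $\Sigma$ over $I_1$, of the form
\[
x\in x_*+T^{-g}U',\qquad|y-Q_*(x)|\le T^gL_0 ,
\]
where $U'$ belongs to the code at $N_b$ and $\|Q_*\|\ll T^{3g-1}L_0$. Take a level $L\asymp T^{3g}L_0$.

By invariance under $\oplus$, the intensity of flaws at level $L$ does not depend on the height. The first choice of $n_1$ makes $x_*$ uniform in an interval of fixed length. By Lemma \ref{lem:regular}, the expected number of flaws within bounded distance of $\Sigma$ is therefore at most $\eps ZL_0$. So outside negligible probability, $P_a$ and $P_b$ are regular and there are at most $\eps pL_0$ such flaws. By Chebyshev's inequality we may also assume that at most $\eps pL_0$ points lie within bounded distance of the boundary of $\Sigma$.

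Take two such polynomials with $d_L\le\eta_j$. By \eqref{eq:scores} and Lemma \ref{lem:match}, their images at step $b$ are at distance $O(\eta_j)$. By Proposition \ref{prop:double}, each regular cell of $I_{N_a,\eta_j}$ is covered by $T^{O(g)}$ sets of $d_L$-diameter $\eta_j$. Apply Lemma \ref{lem:info}(a) with $t=g\log T$, for each $j\le J$.
\end{proof}

Call a pair of indices \emph{bad} if \eqref{eq:bridge} fails. Call $i$ \emph{sound} if, for every power of two $\ell$, at most $\ell/10$ indices within distance $\ell$ of $i$ form a bad pair with it. By Markov's inequality, $i$ is unsound with probability $O(J/T+\eps\log r)=O(\beta)$.

Any two sound indices satisfy \eqref{eq:bridge}. This is immediate if they are at distance at most $8$. Otherwise some index between them forms a bad pair with neither.

Let $\mathcal E_i$ be the event that \eqref{eq:drop} holds at step $i$ and that \eqref{eq:bridge} holds for $(i,i+1)$ with both signs. It does not depend on the $i$th sign, and its average probability is $1-O(\beta)$. On $\mathcal E_i$, the variable
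\[
\xi_i=\min\bigl(\Phi_i-\Phi_{i+1},(C_3+1)\log T\bigr)
\]
has mean at least $\frac12\log T$ over the sign.

Keep step $i$ if $\mathcal E_i$ holds and both $i$ and $i+1$ are sound. Using \eqref{eq:bridge} between consecutive kept steps, and $\Phi_i\ge0$, we obtain
\[
\sum_{i\text{ kept}}\xi_i\le\max_i\Phi_i+C_3\log T\cdot\#\{i\text{ not kept}\}.
\]
Taking means gives $\E\max_i\Phi_i\ge(\frac12-O(\beta))\,r\log T$. The implied constant depends only on the codes, so for small $\beta$ this is $\gg Z^{1-\sigma/2}$. But Proposition \ref{prop:cover} and Lemma \ref{lem:info}(a) give $\E\max_i\Phi_i\ll Z^{1-3\sigma/4}$. This contradiction proves Proposition \ref{prop:key}. \qed

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:main}}
Apply Proposition \ref{prop:key} to $f_i=1-e^{-g_i}$, where $g_i$ runs through a countable dense family of non-negative smooth functions of compact support. Let the number of functions grow, and $\delta_0$ decrease, slowly with $M$. We obtain a sequence with $\log N_{j+1}/\log N_j\to1$ along which every $\mathcal D_N(f_i)$ tends to zero. The processes \eqref{eq:process} have bounded intensity. Their Laplace functionals therefore converge to that of the Poisson process, which proves convergence in distribution.

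Consider the heights of the points with $1\le n\le N$. Let $X_K$ count those in $[0,K]$ whose distance to the next height lies in $A$. The mean of $X_K/K$ over $\alpha_0$ is exactly $G_N(A;P)$. Hence
\[
\E\Bigl|G_N(A;P)-\int_Ae^{-s}ds\Bigr|\le\E\Bigl|\frac{X_K}K-\int_Ae^{-s}ds\Bigr| .
\]
Since $X_K$ has bounded second moment, the right side converges along $N_j$ to its value for the Poisson process. That value tends to zero as $K\to\infty$, by the law of large numbers. \qed

\subsection{Proof of Theorem \ref{thm:ae}}
By Theorem \ref{thm:main} and a diagonal argument, there is a subsequence along which \eqref{eq:gap} holds almost surely for all intervals with rational endpoints. The limit is a continuous probability distribution, so \eqref{eq:gap} then holds for all intervals. Finally, $G_N$ depends only on $\alpha_1,\dots,\alpha_d$ mod $1$. \qed

\appendix

\section{A sampling lemma}\label{app}

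For $A\subset\F_p^2$ and $w:A\to[0,1]$ put
\[
G_{A,w}(\lambda)=\avg_{R\ni\lambda}\ \prod_{\zeta\in A\cap R\setminus\lambda}(1-w(\zeta)).
\]

\begin{lem}\label{lem:sample}
For $K\ge1$ and $\beta>0$ there is $\sigma>0$ with the following property. For large $p$, the pairs $(A,w)$ with $|A|\le Kp$ can be divided into at most $\exp(p^{1-\sigma})$ classes such that, for $(A,w)$ and $(A',w')$ in the same class, $|G_{A,w}(\lambda)-G_{A',w'}(\lambda)|\le4\beta$ for all but $\beta p$ of the $\lambda\in A$.
\end{lem}

\begin{proof}
Let $r$ be large, $\theta=p^{-1/(4r)}$ and $K_1=4/\beta$. Given a probability measure $\pi$ on $\F_p^2$, let $g(R)$ be the indicator of $\pi(R)\le K_1/p$. For $v:A\to[0,1]$ and $j\le r$ put
\[
s_j(\lambda;v)=\avg_{R\ni\lambda}\ g(R)(1-\theta)^{|A\cap R\setminus\lambda|}\,e_j\bigl(v|_{A\cap R\setminus\lambda}\bigr),
\]
where $e_j$ is the $j$th elementary symmetric function.

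\emph{Sampling.} Keep each element of $A$ independently with probability $\theta$. If exactly $j$ elements of $R\setminus\lambda$ are kept, assign to $R$ the product of their values times $g(R)((1-\theta)/\theta)^j$, and otherwise assign $0$. The average over $R\ni\lambda$ has mean $s_j(\lambda;v)$, and each element affects it by $O(p^{-3/4})$. By McDiarmid's inequality \cite{McD}, some sample of size $O(\theta p)$ determines all the $s_j(\lambda;v)$ up to $o(1)$. With values rounded to multiples of $1/p$, it is described by $O(\theta p\log p)$ bits.

\emph{Choice of $\pi$.} Start with the uniform measure. Let $C_j=(K_2r)^{j+1}/j!$, with $K_2$ large in terms of $K$ and $\beta$ only. Put $A_0=A$ and
\[
A_{j+1}=\{\lambda\in A_j\mid s_j(\lambda;1_{A_j})\le C_j\},\qquad m_j=\avg_R\,g(R)(1-\theta)^{|A\cap R|}\binom{|A_j\cap R|}j .
\]
Counting incidences gives $m_{j+1}\le KC_j/(j+1)$ and $\sum_\lambda\pi(\lambda)s_j(\lambda;1_{A_j})\le2K_1m_j$. Hence the set where $s_j(\lambda;1_{A_j})>C_j/2$ has $\pi$-measure at most $4KK_1/(K_2r)$.

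Suppose that $|A_j\setminus A_{j+1}|>\beta p/(4r)$ for some $j\le r$. A sample determines a subset of this set that contains $A_j\setminus A_{j+1}$. Record the sample, double $\pi$ on that subset, renormalise, and start again. Each round increases $\sum_{\lambda\in A}\log\pi(\lambda)$ by at least $\beta p/(8r)$, so there are $O(\log p)$ rounds.

At the end, $A_*=A_{r+1}$ omits at most $\beta p/2$ elements of $A$. For $\lambda\in A_*$ we have $s_r(\lambda;1_{A_*})\le K_3^r$, with $K_3$ independent of $r$. Record samples for $v=1_{A_*}$ and $v=w1_{A_*}$. The class of $(A,w)$ is the whole record. The number of classes is as claimed, with $\sigma=1/(5r)$.

\emph{Comparison.} Two pairs in the same class end with the same $\pi$. Let $\lambda\in A_*$ satisfy $\pi(\lambda)\le K_1/(2p)$; this excludes at most $\beta p$ elements of $A$ in all. Put
\[
F(t)=\avg_{R\ni\lambda}\ g(R)(1-\theta)^{|A\cap R\setminus\lambda|}\prod_{\zeta\in A_*\cap R\setminus\lambda}(1-tw(\zeta)),
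\]
and define $\tilde F$ in the same way from $(A',w')$. The values $F(1)$ and $\tilde F(1)$ are within $\beta/2+2/K_1+K\theta=\beta+o(1)$ of $G_{A,w}(\lambda)$ and $G_{A',w'}(\lambda)$.

Both functions are bounded by $1$ on the disc $|t-1|\le1$. By the Bonferroni inequalities,
\[
|F(t)-\tilde F(t)|\le3\cdot2^{-r}+o(1)\qquad\text{for }0\le t\le1/(2K_3).
\]
By Vitali's convergence theorem, $|F(1)-\tilde F(1)|\le\beta$ once $r$ is large in terms of $K_3$ and $\beta$.
\end{proof}

\end{document}
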